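# ℚ-factorial terminalizations and symplectic resolutions of Coulomb branches

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every connected reductive group $G$ and representation $N$, we construct all ℚ-factorial terminalizations of the Coulomb branch $\mathcal M_C(G,N)$ explicitly. For quivers this proves a conjecture of Weekes, with loops and multiple edges allowed. We then determine exactly which Coulomb branches of quiver gauge theories admit symplectic resolutions.

## 1. Introduction

We work over $\mathbb C$. Let $\mathcal M_C(G,N)$ be the Coulomb branch of Braverman, Finkelberg and Nakajima [BFN]. A *ℚ-factorial terminalization* is a projective birational crepant morphism from a ℚ-factorial terminal variety. Symplectic resolutions are assumed projective, so they are exactly the smooth ℚ-factorial terminalizations.

### Previous results

Weekes [W] proved that Coulomb branches of quivers without loops or multiple edges have symplectic singularities. He showed that their generic flavour partial resolutions $\mathcal M_C^\kappa(Q,\mathbf v,\mathbf w)$ are terminal, and conjectured that these are ℚ-factorial terminalizations [W, §3.4].

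Bellamy [Be] then proved that every $\mathcal M_C(G,N)$ has symplectic singularities. So a ℚ-factorial terminalization exists by the minimal model program, but this neither identifies it nor decides whether it is smooth. Bielawski and Foscolo [BF] attached similar varieties to Weyl-invariant sets of weights and observed that this gives extra deformations. Webster [We2] reduced the classification of symplectic leaves to that of zero-dimensional leaves.

The existence of symplectic resolutions was understood in particular families. These include hypertoric varieties, affine Grassmannian slices [KWWY, Thm. 2.9] and affine type A [NT]. Finkelberg and Goncharov [FG] found a resolution for the $r$-loop quiver with $(\mathbf v,\mathbf w)=(2,1)$, and predicted one for $\mathbf v=2,3$ and any framing.

### New results

Let $T\subset G$ be a maximal torus, with cocharacter lattice $\Lambda$, Lie algebra $\mathfrak t$ and Weyl group $W$. Call a root $\alpha$ *even* if $\alpha^\vee\in2\Lambda$. Form a multiset of primitive characters of $T$ as follows:

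* each nonzero weight $k\xi$ of $N$, with $k\ge1$ and $\xi$ primitive, contributes $k$ copies of $\xi$;
* each even root contributes one copy of itself.

Split this multiset into $W$-orbits $O_1,\dots,O_d$, with repetitions, and pick $\xi_j\in O_j$. We give each orbit its own mass $m_j$. These masses need not come from symmetries of $N$.

In §§2–3 we define an explicit $\mathbb Z^d$-graded Poisson algebra $\mathcal A$ with $m_1,\dots,m_d\in\mathcal A_0$. Let $X_m$ be the fibre of $\operatorname{Spec}\mathcal A_0$ over $m\in\mathbb C^d$, and put
$$X^\kappa=\operatorname{Proj}\bigoplus_{n\ge0}\mathcal A_{n\kappa}/(m_1,\dots,m_d)\mathcal A_{n\kappa}\qquad(\kappa\in\mathbb Z^d).$$
"Generic $\kappa$" means outside a finite union of hyperplanes.

**Theorem A.** *For every $(G,N)$ we have $X_0\cong\mathcal M_C(G,N)$, and the following hold.*

1. *For generic $\kappa$, the variety $X^\kappa$ has symplectic singularities, and $X^\kappa\to\mathcal M_C(G,N)$ is a ℚ-factorial terminalization. Moreover*
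$$\operatorname{Cl}(X^\kappa)_{\mathbb Q}\cong\mathbb Q^d/\{(\xi_j(\nu))_j:\nu\in\Lambda_{\mathbb Q}^W\}.$$
2. *Every ℚ-factorial terminalization of $\mathcal M_C(G,N)$ is of this form.*
3. *The following are equivalent: $\mathcal M_C(G,N)$ has a symplectic resolution; $X^\kappa$ is smooth for all generic $\kappa$; $X_m$ is smooth for general $m$.*

We do not assume that the Coulomb branch is conical.

For quivers, the last condition becomes combinatorial. Let $Q$ be any quiver, with vertex set $I$ and dimension vectors $\mathbf v,\mathbf w$. Add a vertex $\infty$ and $\mathbf w_i$ arrows $\infty\to i$, and set $\mathbf v_\infty=1$. Let $E$ be the resulting set of arrows. The *abelian cover* $\widetilde Q$ has vertex set $(I\cup\{\infty\})\times\mathbb Z^E$ and arrows
$$(s(e),a)\to(t(e),a+1_e)\qquad(e\in E,\ a\in\mathbb Z^E).$$
A dimension vector $\beta$ on $\widetilde Q$ is *admissible* if $\sum_a\beta_{(i,a)}\le\mathbf v_i$ for all $i\in I\cup\{\infty\}$. The Tits form of a quiver is $q(\beta)=\sum_i\beta_i^2-\sum_{i\to j}\beta_i\beta_j$.

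**Theorem B.** *Let $Q$ be any quiver, possibly with loops and multiple edges.*

1. *For generic $\kappa$, the flavour partial resolution $\mathcal M_C^\kappa(Q,\mathbf v,\mathbf w)$ is a ℚ-factorial terminalization, and all ℚ-factorial terminalizations arise this way. In particular, Weekes's conjecture holds.*
2. *$\mathcal M_C(Q,\mathbf v,\mathbf w)$ has a symplectic resolution if and only if $q(\beta)>0$ for every nonzero admissible $\beta$.*

**Corollary C.**

1. *For the one-vertex quiver with $r\ge2$ loops and any framing, a symplectic resolution exists if and only if $\mathbf v\le3$. So the prediction of [FG] is true and sharp.*
2. *If $Q$ is a tree, a symplectic resolution exists if and only if every $0\ne\beta\le\mathbf v$ satisfies $q_Q(\beta)\ge1$, and also $q_Q(\beta)\ge\beta_i$ whenever $\mathbf w_i>0$.*

**Sources of ideas.** Our definition of $\mathcal A$ as an intersection follows Teleman [T], and the use of $W$-invariant weight data follows [BF]. Proposition 2.2 is an algebraic version of the monopole basis of [BFN, §6], built from Demazure operators in the spirit of [We1]. Lemma 4.1 and Theorem A(3) are modelled on Namikawa's theory for conical varieties [N2]. Proposition 4.3 and Lemmas 7.1–7.2 are close to the study of leaves in [We2]; we prove them directly.

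## 2. The algebra attached to a multiset of weights

### 2.1. Definition

A *theory* is a triple $(G,F,\Xi)$. Here $F$ is a torus with cocharacter lattice $\Lambda_F$ and Lie algebra $\mathfrak f$, and $\Xi$ is a finite $W$-stable multiset of characters of $T\times F$, each nontrivial on $F$. In particular no $\chi\in\Xi$ is proportional to a root. Write $\bar\chi=\chi|_T$.

Put $\tilde\Lambda=\Lambda\oplus\Lambda_F$, $\tilde{\mathfrak t}=\mathfrak t\oplus\mathfrak f$, $R=\mathbb C[\tilde{\mathfrak t}]$ and $K=\operatorname{Frac}R$. Write elements of the group algebra $K[\tilde\Lambda]$ as $f=\sum f_\lambda u^\lambda$. This algebra carries a $W$-action, a $\Lambda_F$-grading and the Poisson bracket
$$\{fu^\lambda,gu^\mu\}=(f\,\partial_\lambda g-g\,\partial_\mu f)\,u^{\lambda+\mu}\qquad(f,g\in K).$$
Set
$$\delta=\prod_{\alpha>0}\alpha,\qquad c_\lambda=\prod_{\chi\in\Xi}\chi^{\max(0,-\chi(\lambda))},\qquad y_\alpha=\frac{u^{\alpha^\vee}-1}{\alpha},$$
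and define the following subrings of $K[\tilde\Lambda]$:
$$\mathcal T=\bigoplus_\lambda c_\lambda R[\delta^{-1}]u^\lambda,\qquad \mathcal P_\alpha=R[\alpha/\delta][\tilde\Lambda][y_\alpha],\qquad\mathcal P=\bigcap_{\alpha>0}\mathcal P_\alpha,$$
$$\mathcal B=\mathcal T\cap\mathcal P,\qquad\mathcal A=\mathcal A(G,\Xi)=\mathcal B^W.$$
Since $\alpha,\,u^{\alpha^\vee}-1$ is a regular sequence,
$$\mathcal P_\alpha/\alpha\mathcal P_\alpha=\big(R[\alpha/\delta]/(\alpha)\big)[\tilde\Lambda/\mathbb Z\alpha^\vee][y_\alpha],\tag{2.1}$$
where $y_\alpha$ is a polynomial variable. The reflection $s_\alpha$ acts trivially on this quotient, because $s_\alpha y_\alpha=u^{-\alpha^\vee}y_\alpha$.

**Lemma 2.1.** *Let $D$ be a domain and $\alpha\in D$ a prime element. Suppose the powers of $\zeta$ occurring in $f\in D[\zeta^{\pm1},(\zeta-1)/\alpha]$ lie in an interval of length $\ell$. Then $\alpha^\ell f\in D[\zeta^{\pm1}]$.*

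*Proof.* Write $f=\sum_{i=0}^kg_i((\zeta-1)/\alpha)^i$ with $g_i\in D[\zeta^{\pm1}]$ and $k$ minimal. If $k>0$, minimality gives $\alpha\nmid g_k$. Then $\alpha^kf\equiv g_k(\zeta-1)^k\not\equiv0\pmod\alpha$, so $k\le\ell$. ∎

### 2.2. A basis

Fix a $W$-invariant Euclidean norm on $\tilde\Lambda_{\mathbb R}$. For dominant $\lambda\in\tilde\Lambda$, with stabilizer $W_\lambda$, put
$$a_\lambda=c_\lambda\prod_{\alpha>0}\alpha^{-\alpha(\lambda)}.$$
For $h\in R^{W_\lambda}$, a *monopole operator of type $(\lambda,h)$* is an element of $\mathcal A$ supported in $\operatorname{conv}(W\lambda)$ whose $u^\lambda$-coefficient is $ha_\lambda$.

**Proposition 2.2.**

(a) *Monopole operators of every type exist.*

(b) *For each dominant $\lambda$, let $h$ run through a $\mathbb C[\mathfrak t]^W$-basis of $\mathbb C[\mathfrak t]^{W_\lambda}$. Any choice of one monopole operator of each such type is an $R^W$-basis of $\mathcal A$.*

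(c) *$\mathcal B=R\otimes_{R^W}\mathcal A$.*

*Proof.* For $p\in\tilde\Lambda_{\mathbb R}$ define
$$M(p)=\mathcal P\cap\bigoplus_\lambda\Big(\prod_\chi\chi^{\max(0,\lfloor\chi(p)\rfloor-\chi(\lambda))}\Big)R[\delta^{-1}]u^\lambda .$$
Then $M(0)=\mathcal B$, and $u^\mu w\,M(p)=M(\mu+wp)$ for $\mu\in\tilde\Lambda$, $w\in W$. Multiplication by
$$c(p,p')=\prod_\chi\chi^{\max(0,\lfloor\chi(p')\rfloor-\lfloor\chi(p)\rfloor)}$$
sends $M(p)$ into $M(p')$.

Suppose $\alpha(p)=k\in\mathbb Z$. The affine reflection $s=u^{k\alpha^\vee}s_\alpha$ fixes $p$ and acts trivially on (2.1). Hence $\alpha^{-1}(1-s)$ preserves $M(p)$.

For $p=0$, this makes $\mathcal B$ a module over the nil-Hecke algebra $\operatorname{End}_{R^W}(R)$. Part (c) follows by Morita equivalence.

In general, let $W_p$ be the finite group generated by these affine reflections. Let $\delta_p$ be the product of the positive roots that are integral at $p$. The operator
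$$\nabla_p=\delta_p^{-1}\sum_{\sigma\in W_p}\operatorname{sgn}(\sigma)\,\sigma$$
is the Demazure operator of the longest element of $W_p$. It is a composite of operators $\alpha^{-1}(1-s)$, so it preserves $M(p)$.

(a) We may assume $\lambda\neq0$. Let $r\ge1$ be a common multiple of the nonzero integers $\alpha(\lambda)$. For $0\le j\le r$ put
$$p_j=(1-j/r)\lambda,\qquad\Pi_j=p_j+(j/r)\operatorname{conv}(W\lambda).$$
Let $\delta^\lambda$ be the product of the positive roots vanishing on $\lambda$. Define $g_j\in M(p_j)$ by
$$g_0=hu^\lambda,\qquad g_j=|W_\lambda|^{-1}\,\nabla_{p_j}\big(\delta^\lambda\,c(p_{j-1},p_j)\,g_{j-1}\big).$$

The polytope $\Pi_{j-1}$ is obtained by shrinking $\Pi_j$ towards its vertex $\lambda$, so it contains no other vertex of $\Pi_j$. The group $W_{p_j}$ preserves $\Pi_j$. For $j\geq1$ the stabilizer of $\lambda$ in $W_{p_j}$ is $W_\lambda$, since an affine map fixing $\lambda$ and $p_j$ also fixes $0$.

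By induction, $g_j$ is supported in $\Pi_j$, and its $u^\lambda$-coefficient is $W_\lambda$-invariant and satisfies
$$(g_j)_\lambda=(\delta^\lambda/\delta_{p_j})\,c(p_{j-1},p_j)\,(g_{j-1})_\lambda.$$
The factors $c(p_{j-1},p_j)$ multiply to $c_\lambda$. A root with $\alpha(\lambda)>0$ is integral at exactly $\alpha(\lambda)$ of the points $p_1,\dots,p_r$. So $g_r\in\mathcal B^W$ has type $(\lambda,h)$.

(b) Let $0\ne f\in\mathcal A$, and let $\lambda$ be a dominant element of maximal norm in its support. The support meets $\lambda+\mathbb Z\alpha^\vee$ only between $\lambda$ and $s_\alpha\lambda$. By Lemma 2.1, $f_\lambda$ has a pole of order at most $\alpha(\lambda)$ along each $\alpha>0$.

Also $f_\lambda$ lies in $c_\lambda R[\delta^{-1}]$ and is $W_\lambda$-invariant. Hence $f_\lambda\in a_\lambda R^{W_\lambda}$. Subtracting monopole operators and inducting on the norm proves that they span. Looking at coefficients of maximal norm proves that they are independent. ∎

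The hyperplanes $\ker\alpha$ and $\ker\chi$ cut the dominant cone into finitely many relatively open rational cones $\sigma$. The group $W_\lambda$ is constant on each $\sigma$. For $\lambda,\mu\in\bar\sigma$, a product of monopole operators of types $(\lambda,h)$ and $(\mu,h')$ has type $(\lambda+\mu,hh')$. By Gordan's lemma there are finitely many $\lambda_k\in\sigma$ and $\mu_i\in\bar\sigma$ such that
$$\sigma\cap\tilde\Lambda=\bigcup_k\Big(\lambda_k+\sum_i\mathbb Z_{\ge0}\,\mu_i\Big).\tag{2.2}$$
Hence $\mathcal A$ is finitely generated. A decomposition (2.2) also exists with $\Lambda$ in place of $\tilde\Lambda$.

### 2.3. Comparison with the BFN construction

Suppose $\Xi$ is the weight multiset of a representation $N$ of $G\times F$. We use three standard properties of the Poisson embedding
$$\mathbf z^*\iota_*^{-1}:\mathbb C[\mathcal M_C(G\times F,N)]\hookrightarrow K[\tilde\Lambda]^W.$$

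* It factors through the algebra for $N=0$ [BFN, Lemma 5.11], which lies in $\mathcal P$ [BFM, Thm. 2.12].
* Its image lies in $\mathcal T$, which is the Coulomb branch algebra of $(T\times F,N)$ with the roots inverted [BFN, §4(vi), Rem. 5.23].
* A class supported over $\overline{\mathrm{Gr}^\lambda}$ and extending $h\cap[\mathcal R_\lambda]$ has image supported in $\operatorname{conv}(W\lambda)$, with $u^\lambda$-coefficient $\pm ha_\lambda$. This is the fixed-point formula on $\mathrm{Gr}^\lambda$; see [BFN, §6(i), Prop. 6.6].

By Proposition 2.2(b), the image is exactly $\mathcal A$.

In particular, $\mathcal P^W$ is the algebra of the pure theory $N=0$. Its spectrum is the universal centralizer, which is smooth [BFM]. For arbitrary $\Xi$, the algebra $\mathcal A=\mathcal T^W\cap\mathcal P^W$ is therefore an intersection of two normal Poisson algebras [BFN, Prop. 6.12]. So **$\mathcal A$ is normal and Poisson**.

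Put
$$\mathfrak X=\operatorname{Spec}\mathcal A_0,\qquad\mathfrak X^\kappa=\operatorname{Proj}\bigoplus_{n\ge0}\mathcal A_{n\kappa}.$$
Both are flat over $\tilde{\mathfrak t}/W$. Let $X_m$ be the fibre of $\mathfrak X$ over $m\in\mathfrak f$, and let $X^\kappa$ be the fibre of $\mathfrak X^\kappa$ over $0$. When $\Xi$ comes from a representation, $X_0=\mathcal M_C(G,N)$ and $X^\kappa$ is the flavour partial resolution $\mathcal M^\kappa_C(G,N)$ of [BFN, §3(ix)] and [W].

By Proposition 2.2(b), the members of $\Xi$ with $\bar\chi=0$ only multiply $\mathcal A_{n\kappa}$ by the $n$-th power of a fixed element of $\mathbb C[\mathfrak f]$. Deleting them changes neither $\mathfrak X$ nor $\mathfrak X^\kappa$. **From now on we assume $\bar\chi\ne0$ for all $\chi\in\Xi$.**

Each $a_\lambda$ then stays nonzero under any linear substitution $\mathfrak f'\to\mathfrak f$. So, by Proposition 2.2(b), $\mathcal A\otimes_{\mathbb C[\mathfrak f]}\mathbb C[\mathfrak f']$ embeds in $\mathbb C(\mathfrak t\oplus\mathfrak f')[\tilde\Lambda]$. In particular
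$$\bar{\mathcal A}=\mathcal A/\mathfrak f^*\mathcal A\subset\mathbb C(\mathfrak t)[\tilde\Lambda]$$
is a domain, and $X^\kappa$ is integral.

The elements $c_{\pm\kappa}u^{\pm\kappa}\in\mathcal A$ have product $\prod\chi^{|\chi(\kappa)|}$. Hence the projective Poisson morphism $\pi:X^\kappa\to X_0$ is an isomorphism where $\prod\bar\chi\neq0$.

### 2.4. Localization

For $x\in\tilde{\mathfrak t}$, let $G_x$ be its centralizer, with Weyl group $W^{(x)}$. Let $\Xi_x=\{\chi\in\Xi:\chi(x)=0\}$. Let $g$ be the product of all roots and members of $\Xi$ that do not vanish at $x$.

**Lemma 2.3.** *We have $\mathcal A(G_x,\Xi_x)[g^{-1}]=\mathcal A\otimes_{R^W}R^{W^{(x)}}[g^{-1}]$, and this base change is étale.*

*Proof.* By their definitions, the algebras $\mathcal B$ of the two theories agree after inverting $g$. Apply Proposition 2.2(c) and take $W^{(x)}$-invariants. The base change is étale because the $W$-stabilizer of any point with $g\ne0$ lies in $W^{(x)}$. ∎

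## 3. The extra masses

Call a theory *universal* if no root is even, $F=(\mathbb C^\times)^d$, and
$$\Xi=\bigsqcup_{j=1}^d\Xi_j,\qquad\Xi_j=\{\xi+m_j:\xi\in O_j\},$$
where each $O_j$ is a $W$-orbit of primitive characters.

Given $(G,N)$, replace $(\alpha,\alpha^\vee)$ by $(2\alpha,\alpha^\vee/2)$ for each even root $\alpha$. This gives the root datum of a group $G^\natural$ with the same $T$ and $W$ and no even roots. Together with the orbits $O_j$ of §1, it defines a universal theory. **The algebra in Theorem A is $\mathcal A(G^\natural,\Xi)$.**

**Proposition 3.1.** *For this theory, $X_0\cong\mathcal M_C(G,N)$ as Poisson varieties.*

*Proof.* Let $\mathbb C^\times$ scale $N$, with mass $z$. Put $\Xi_N=\{\varphi+z\}$, where $\varphi$ runs over the nonzero weights of $N$. Substitute $m_j=z/k$ if $O_j$ comes from weights $k\xi$, and $m_j=0$ if it comes from even roots.

For dominant $\lambda\in\Lambda$, this substitution turns $a_\lambda$ for $(G^\natural,\Xi)$ into a nonzero constant multiple of $a_\lambda$ for $(G,\Xi_N)$. Indeed, $k$ copies of $\xi+z/k$ contribute the same factor as $k\xi+z$, up to a constant. An even root $\alpha>0$ contributes $(-\alpha)^{\alpha(\lambda)}(2\alpha)^{-2\alpha(\lambda)}$.

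So it suffices to show that the substitution maps $\mathcal A_0(G^\natural,\Xi)$ into $\mathcal A_0(G,\Xi_N)$. By Proposition 2.2(b) it then takes a basis to a basis, and we can set $z=0$.

Membership in $\mathcal T$ is clearly preserved, as is membership in $\mathcal P_\alpha$ for $\alpha$ not even. Let $\alpha$ be even, and let $m$ be the mass of the orbit it contributes. Put $\zeta=u^{\alpha^\vee/2}$ and $D=R[\alpha/\delta][\Lambda\cap\ker\alpha]$. Then $\mathcal A_0(G^\natural,\Xi)$ lies in the $D$-algebra
$$C=\Big\{\sum f_k\zeta^k\in D\big[\zeta^{\pm1},\tfrac{\zeta-1}\alpha\big]\ :\ f_{\pm k}\in(m\mp\alpha)^kD[\alpha^{-1}]\text{ for all }k\ge0\Big\}.$$
This algebra contains
$$p=\frac{(m-\alpha)\zeta-m}{\alpha},\qquad p'=\frac{(m-\alpha)\zeta+(m+\alpha)\zeta^{-1}-2m}{\alpha^2}.$$

We claim that $p$ and $p'$ generate $C$ over $D$. Suppose $f\in C$ has exponents in $[-k,k]$, with $k\ge1$. By Lemma 2.1, subtracting a $D$-multiple of $p'^k$ removes the term $\zeta^{-k}$. By the same lemma, subtracting a $D$-multiple of $p\,p'^{k-1}$ then removes the term $\zeta^k$. If $k=0$, then $f\in D$. The claim follows by induction.

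At $m=0$ we have $p=-\zeta$ and $p'=-\zeta^{-1}(u^{\alpha^\vee}-1)/\alpha$. Both lie in the ring $\mathcal P_\alpha$ for $G$. ∎

## 4. Singularities

Fix homogeneous generators of $\mathcal A$. We require a generic $\kappa$ to lie in no proper subspace spanned by degrees of generators.

The scheme $\mathfrak X^\kappa$ is covered by finitely many charts $\operatorname{Spec}\mathcal A[s^{-1}]_0$. Here $s$ is a monomial in the generators whose degree is a positive multiple of $\kappa$. By genericity, the degrees of the factors of $s$ span $\Lambda_F\otimes\mathbb Q$.

So there is a finite-index subgroup $\Gamma\subset\Lambda_F$ such that each $\mathcal A[s^{-1}]$ has a homogeneous unit of every degree $\nu\in\Gamma$. The modules $\mathcal A[s^{-1}]_\nu$ glue to line bundles $L_\nu$, with $L_\nu\otimes L_{\nu'}=L_{\nu+\nu'}$.

**Lemma 4.1.** *Let $\kappa$ be generic.*

(a) *At every closed point, $\mathfrak X^\kappa\to\mathfrak f$ is formally the product of its fibre with $\mathfrak f$. Hence $X^\kappa$ is normal, every component of $\operatorname{Sing}\mathfrak X^\kappa$ dominates $\mathfrak f$, and $\operatorname{Sing}X^\kappa=X^\kappa\cap\operatorname{Sing}\mathfrak X^\kappa$, with the same local codimensions.*

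(b) *If $X_0$ has symplectic singularities, then so does $X^\kappa$, and $\pi$ is crepant.*

*Proof.* (a) Let $b\in\mathcal A[s^{-1}]$ be a unit of degree $\nu$. Then $b^{-1}\{b,-\}$ is a derivation of $\mathcal A[s^{-1}]_0$, and it sends $m\in\mathfrak f^*$ to the constant $m(\nu)$. So all constant vector fields on $\mathfrak f$ lift to each chart. The product decomposition follows from the Nagata–Zariski–Lipman theorem [Ma, Thm. 30.1]. The other statements follow because $\mathfrak X^\kappa$ is normal.

(b) The symplectic form of $X_0$ pulls back to a regular form on any resolution of $X^\kappa$, and so on the smooth locus of $X^\kappa$. There it is generically inverse to the regular Poisson bivector. It is therefore nondegenerate everywhere on the smooth locus. ∎

A *flat* is an intersection of hyperplanes $\ker\alpha$, $\ker\chi$ in $\tilde{\mathfrak t}$. It is *horizontal* if it surjects onto $\mathfrak f$. Non-horizontal flats have codimension at least $2$, since all $\bar\chi$ are nonzero.

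**Lemma 4.2.** *The map $\mathfrak X^\kappa\to\mathfrak X$ is an isomorphism over a dense open subset of $\mathfrak f$. For generic $\kappa$ and $\nu\in\Gamma$, we have $H^0(\mathfrak X^\kappa,L_\nu)=\mathcal A_\nu$.*

*Proof.* Suppose the smallest flat containing $x$ is horizontal. It contains some $\lambda\in\tilde\Lambda$ lying over a positive multiple of $\kappa$, and $u^\lambda$ is a unit of $\mathcal A(G_x,\Xi_x)$. By Lemma 2.3, over a neighbourhood of $x$ all points of $\operatorname{Spec}\mathcal A$ are $\kappa$-semistable and $\mathfrak X^\kappa\to\mathfrak X$ is an isomorphism. This proves the first claim.

By flatness, it also shows that the unstable locus in $\operatorname{Spec}\mathcal A$ has codimension at least $2$. The second claim follows from normality of $\mathcal A$. ∎

The next result shows that singularities cannot escape to infinity as the masses tend to zero. We use the fact that the ideal of each component of the singular locus is stable under all derivations [Se]. In particular, it is a Poisson ideal.

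**Proposition 4.3.** *Let $Z$ be a component of $\operatorname{Sing}\mathfrak X$ that dominates $\mathfrak f$. Then $Z$ meets $X_0$. If the theory is universal, $Z$ has codimension at least $4$.*

*Proof.* *Step 1: localization.* Take the closure of the image of $Z$ in $\tilde{\mathfrak t}/W$, and let $S_0$ be a component of its preimage in $\tilde{\mathfrak t}$. Let $S$ be the smallest flat containing $S_0$. It is horizontal.

Put $\mathfrak z=S\cap\mathfrak t$ and take a general $z\in\mathfrak z$. Let $\mathcal A'$, $\mathfrak X'$, $W'$ belong to the theory $(G_z,F,\Xi_z)$, and let $g$ be as in Lemma 2.3.

A root or weight vanishing on $S_0$ vanishes on $\mathfrak z$, so $g|_{S_0}\ne0$. Hence the generic point of $Z$ lifts, along the étale map $\mathfrak X'_{g\ne0}\to\mathfrak X$, to a point over the image of $S_0$. Let $Z'\subset\mathfrak X'$ be the closure of this lift. It is a component of $\operatorname{Sing}\mathfrak X'$, it has dimension $\dim Z$, and it lies over the image of $S$. Let $J\subset\mathcal A_0'$ be its ideal.

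*Step 2: $\mathcal A_0'/J$ is finite over $R^{W'}[\Lambda\cap\mathfrak z]$.* Choose a $W'$-invariant positive semidefinite quadratic form $\Theta$ on $\mathfrak t_{\mathbb R}$ with radical $\mathfrak z_{\mathbb R}$. Since $S/\mathfrak z\cong\mathfrak f$, there is $\Theta'\in\mathbb C[\mathfrak f]$ with $\Theta=\Theta'$ on $S$. Thus $\Theta-\Theta'\in J$.

Let $b$ be a monopole operator of type $(\mu,1)$, with $\mu\in\Lambda$. Then $\{b,\{b,\Theta-\Theta'\}\}$ lies in $J$. It is supported in $\operatorname{conv}(2W'\mu)$, and its $u^{2\mu}$-coefficient is
$$a_\mu^2\,\partial_\mu^2\Theta=2\Theta(\mu)\,a_{2\mu}.$$
So $J$ contains a monopole operator of type $(2\mu,1)$ for every dominant $\mu\in\Lambda\setminus\mathfrak z$.

Write a dominant $\lambda\in\Lambda$ as $\lambda_k+\sum n_i\mu_i$, as in (2.2). If $n_i\ge2$ for some $\mu_i\notin\mathfrak z$, then $J$ contains monopole operators of all types $(\lambda,h)$. The remaining $\lambda$ lie in finitely many cosets of $\Lambda\cap\mathfrak z$. Proposition 2.2(b) now gives the claim.

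*Step 3: $Z$ meets $X_0$.* By Step 2, the map
$$Z'\to\tilde{\mathfrak t}/W'\times\operatorname{Spec}\mathbb C[\Lambda\cap\mathfrak z]$$
is finite, so its image is closed. Scaling $\tilde{\mathfrak t}$ while fixing all $u^\lambda$ defines a $\mathbb C^\times$-action on $\mathfrak X'$. This action preserves $Z'$, so $Z'$ has a point over $0\in\tilde{\mathfrak t}$.

Translations by $\mathfrak z$ also act on $\mathfrak X'$ and preserve $Z'$. So $Z'$ has a point over $z$. As $g(z)\ne0$, this point maps to a point of $Z\cap X_0$.

*Step 4: codimension.* Finiteness gives $\dim Z\le\dim S+\dim\mathfrak z$. Equivalently, $\operatorname{codim}Z\ge2\operatorname{codim}S$.

Suppose the theory is universal and $\operatorname{codim}S\le1$. No two members of $\Xi$ are proportional. So, at a general $x\in S_0$, the localized theory is either pure, or abelian with a single weight $\chi$ for which $\bar\chi$ is primitive. In the second case its degree-zero algebra is
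$$R[\Lambda\cap\ker\bar\chi][y_+,y_-]/(y_+y_--\chi).$$
In both cases the localized family is smooth. By Lemma 2.3 this contradicts $Z\subset\operatorname{Sing}\mathfrak X$. ∎

**Corollary 4.4.** *For a universal theory and generic $\kappa$, the locus $\operatorname{Sing}X^\kappa$ has codimension at least $4$. If $X^\kappa$ is smooth, the general $X_m$ is smooth. If $X^\kappa$ is singular, the general $X_m$ is singular.*

*Proof.* By Lemmas 4.1 and 4.2, the components of $\operatorname{Sing}\mathfrak X^\kappa$ correspond birationally to the components of $\operatorname{Sing}\mathfrak X$ that dominate $\mathfrak f$. By properness each maps onto its counterpart. By Proposition 4.3, each has codimension at least $4$ and meets $X^\kappa$. Now apply Lemma 4.1(a) and generic smoothness. ∎

## 5. ℚ-factoriality

**Proposition 5.1.** *For a universal theory and generic $\kappa$, the classes of the $L_\nu$ span $\operatorname{Cl}(X^\kappa)_{\mathbb Q}$, with the relations stated in Theorem A(1). In particular $X^\kappa$ is ℚ-factorial. Moreover, every prime divisor of $X^\kappa$ has image of codimension at most $2$ in $X_0$.*

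*Proof.* We enlarge the excluded set of hyperplanes so that all $\kappa_j\ne0$, and so that Lemma 4.1 also applies to the finitely many rank-one theories in Step 4.

*Step 1: we may assume all $\kappa_j>0$.* Consider the $W$-equivariant graded $K$-algebra automorphism
$$u^\lambda\mapsto\Big(\prod_{\chi\in\Xi_j}\chi^{\chi(\lambda)}\Big)u^\lambda.$$
It takes $\mathcal T$ to the corresponding ring for the theory in which $\Xi_j$ is replaced by $-\Xi_j$.

Pairing $\chi$ with $s_\alpha\chi$ shows that $\prod_{\chi\in\Xi_j}\chi^{\chi(\alpha^\vee)}\equiv1\pmod\alpha$. So the automorphism preserves $\mathcal P_\alpha[\Xi^{-1}]$. By (2.1), each $\chi$ is a nonzerodivisor modulo $\alpha$, and so $\mathcal T\cap\mathcal P_\alpha[\Xi^{-1}]=\mathcal T\cap\mathcal P_\alpha$.

The two theories therefore have isomorphic algebras. The new theory is universal, with mass coordinate $-m_j$.

*Step 2: an open set with torsion class group.* Now $u^\kappa\in\mathcal A$ and $\mathcal A[u^{-\kappa}]=\mathcal P^W$. So the open set $U=\{u^\kappa\ne0\}\subset X^\kappa$ is the pure Coulomb branch $\operatorname{Spec}P^W$, where $P$ denotes $\mathcal P$ for trivial $F$.

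The ring $P$ is free over $\mathbb C[\mathfrak t]$, so $P/\alpha P$ embeds in the ring (2.1). That ring is a domain: no root is even, so $\alpha^\vee$ is primitive. Thus the roots are prime elements of $P$. Since $P[\delta^{-1}]=\mathbb C[\mathfrak t][\delta^{-1}][\Lambda]$ is factorial, Nagata's criterion shows that $P$ is factorial.

Consequently $\operatorname{Cl}(U)$ is torsion. Also, the units on $U$ are the nonzero scalar multiples of the $u^\nu$ with $\nu\in\Lambda^W$.

Let $D_1,\dots,D_k$ be the prime divisors in $X^\kappa\setminus U$; we call them *boundary divisors*. For $\nu\in\Gamma$, the element $u^\nu$ is a rational section of $L_\nu$ that trivializes it over $U$. Its divisor $E_\nu\in\bigoplus\mathbb ZD_i$ is Cartier.

*Step 3: the homomorphism $\nu\mapsto E_\nu$ is injective.* Suppose $E_\nu=0$ and $\nu_j\ne0$. By normality of $X^\kappa$, the functions $u^{\pm\nu}$ are regular on the semistable locus of $\operatorname{Spec}\bar{\mathcal A}$.

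Since $O_j$ consists of primitive characters, there is a dominant $\lambda\in\tilde\Lambda$ over $\kappa$ with $\chi_0(\lambda)=0$ for some $\chi_0\in\Xi_j$. Let $b\in\bar{\mathcal A}_\kappa$ be the image of a monopole operator of type $(\lambda,1)$. The locus $b\ne0$ is semistable, so $b^nu^{\pm\nu}\in\bar{\mathcal A}$ for large $n$.

Expanding in the monopole basis shows that $a_{n\lambda}/a_{n\lambda\pm\nu}$ restricts to a polynomial on $\mathfrak t$. Put $\phi(\mu)=\sum_\chi\max(0,-\chi(\mu))$. Comparing degrees gives $\phi(n\lambda\pm\nu)\le\phi(n\lambda)$.

On the other hand, every summand of $\phi$ is convex, and the summand for $\chi_0$ gives
$$\phi(n\lambda+\nu)+\phi(n\lambda-\nu)\ge2\phi(n\lambda)+|\nu_j|.$$
This is a contradiction.

*Step 4: $k\le d$.* Each $D_i$ lies over $\{\prod\bar\chi=0\}$. By flatness over $\mathfrak t/W$, it dominates the image of a hyperplane $H=\ker\xi$, with $\xi$ in some $O_j$.

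Let $n\ge1$ be the number of indices $j$ for which $O_j$ meets $\{\pm\xi\}$. Summed over the $W$-conjugacy classes of such hyperplanes, these numbers give $d$. So it suffices to show that at most $n$ boundary divisors dominate the image of $H$.

Apply Lemma 2.3 at a general point of $H$. This gives a theory $(G',F,\Xi')$ with $\Xi'=\{\chi\in\Xi:\bar\chi=\pm\xi\}$.

*Case 1: $H$ is not a root hyperplane.* Then $G'=T$. The localized $X^\kappa$ is the product of the cotangent bundle of a torus with the toric surface of the polyhedron
$$\Big\{(a,b)\in\mathbb R^2:\ b\ge\sum_{\pm\xi+m_j\in\Xi'}\max(0,\mp a-\kappa_j)\Big\}.$$
The section $u^\kappa$ is the point $(0,0)$, which is interior to an edge. The boundary divisors correspond to the other edges, of which there are at most $|\Xi'|$.

If $-\xi\notin W\xi$, then $|\Xi'|=n$. Otherwise $|\Xi'|=2n$, and an element $w$ with $w\xi=-\xi$ exchanges these divisors in pairs. Paired divisors have the same image in the original $X^\kappa$. In both situations we get at most $n$.

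*Case 2: $H=\ker\alpha$ for a root $\alpha$.* Then $\Xi'$ consists of $n$ pairs $\pm\xi+m_j$, and up to sign $\alpha$ is $2\xi$ or $\xi$.

If $\alpha=2\xi$, then $G'$ is the product of $SL_2$ and a torus. If $\alpha=\xi$, enlarge $\Lambda$ to $\Lambda+\mathbb Z\alpha^\vee/2$. This replaces $X^\kappa$ by a finite cover, which cannot decrease the number of boundary divisors. It makes $G'$ the product of $PGL_2$ and a torus.

Dropping the torus factor leaves a surface $Y$. It is the flavour partial resolution for $SL_2$ with $n$ standard representations, or for $PGL_2$ with $n$ adjoint representations. Put $\epsilon=0$ in the first case and $\epsilon=1$ in the second. By [BFN, Lemma 6.9], the Coulomb branch is the surface
$$x^2=zy^2-z^{n+\epsilon-1},$$
where $z$ is the coordinate on $\mathfrak t/W$.

This surface has type $D_{n+\epsilon}$; it is smooth if $n+\epsilon=1$, and $D_2=2A_1$, $D_3=A_3$. In its minimal resolution, the fibre $z=0$ has $n+\epsilon+1$ components. By Lemma 4.1, $Y$ is normal and crepant, so it is dominated by the minimal resolution. By (2.1), the fibre $z=0$ in the pure open subset of $Y$ has $\epsilon+1$ components. So there are at most $n$ boundary divisors.

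*Step 5: conclusion.* By Steps 3 and 4, $k=d$ and the $E_\nu$ span $\bigoplus\mathbb QD_i$. Now use the exact sequence
$$\mathcal O(U)^\times\to\bigoplus\mathbb ZD_i\to\operatorname{Cl}(X^\kappa)\to\operatorname{Cl}(U)\to0.$$
With Step 2, it shows that the $L_\nu$ span $\operatorname{Cl}(X^\kappa)_{\mathbb Q}$.

For $\nu\in\Lambda^W$, put $\nu'=(\xi_j(\nu))_j\in\Lambda_F$. All roots and weights vanish on $\nu-\nu'$, so $u^{\nu-\nu'}$ is a unit of $\mathcal A$. Hence $\operatorname{div}(u^\nu)=E_{\nu'}$ as ℚ-divisors. This gives the stated relations.

Finally, an exceptional divisor of $\pi$ also dominates the image of one of the hyperplanes $H$. Over a general point of $H$, Step 4 shows that the fibres of $\pi$ have dimension at most $1$. So the image of the divisor has codimension $2$. ∎

## 6. Proof of Theorem A

Write $X=X_0$, which is $\mathcal M_C(G,N)$ by Proposition 3.1.

**(1)** By [Be] and Lemma 4.1, $X^\kappa$ has symplectic singularities and $\pi$ is crepant. By Corollary 4.4 its singular locus has codimension at least $4$. Such a symplectic variety is terminal [N1, Cor. 1]. Proposition 5.1 gives the rest.

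**(2)** Let $Y\to X$ be a ℚ-factorial terminalization, and fix a generic $\kappa$. Every terminalization extracts exactly the exceptional divisors of discrepancy zero. So $Y$ and $X^\kappa$ are isomorphic in codimension one over $X$.

The ample cone of $Y$ is open in $\operatorname{Cl}(Y)_{\mathbb Q}=\operatorname{Cl}(X^\kappa)_{\mathbb Q}$. By Proposition 5.1, there is a generic $\theta\in\Gamma$ such that the transform of $L_\theta$ is an ample line bundle on $Y$.

Let $V\subset X$ be the largest open set over which $Y$ and $X^\kappa$ are isomorphic. It contains every point of codimension at most $2$, because over a two-dimensional local ring of $X$ both are the minimal resolution.

On $X^\kappa$, the bundle $L_\theta$ is relatively ample over $V$. Relative ampleness is an open condition on the base. So $L_\theta$ is relatively ample on $\mathfrak X^\kappa$ over a neighbourhood of $V$ in $\mathfrak X$. By Lemma 4.2,
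$$\mathfrak X^\theta=\operatorname{Proj}\bigoplus_{n\ge0}H^0(\mathfrak X^\kappa,L_\theta^{\otimes n}).$$
Hence $\mathfrak X^\theta\cong\mathfrak X^\kappa$ over that neighbourhood. Restricting to $m=0$ gives $X^\theta|_V\cong Y|_V$, and this isomorphism matches ample line bundles on $X^\theta$ and $Y$.

By (1), $X^\theta$ is also isomorphic to $X^\kappa$ in codimension one. So the last claim of Proposition 5.1 shows that $X^\theta|_V$ and $Y|_V$ have complements of codimension at least $2$. The section rings of the two ample bundles therefore agree, and $Y\cong X^\theta$ over $X$.

**(3)** By (1) and (2), a symplectic resolution exists exactly when some generic $X^\kappa$ is smooth. By Corollary 4.4, this is equivalent to smoothness of the general $X_m$, which does not depend on $\kappa$. ∎

## 7. Quivers

The group $\prod GL(\mathbf v_i)$ has no even roots. For each arrow $e\in E$, the nonzero weights of the corresponding summand of $N$, if there are any, form one $W$-orbit of primitive characters. The flavour torus of [W] scales these summands independently.

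After discarding zero weights and unused factors of the flavour torus, we therefore get exactly the universal theory of §3. So **Theorem B(1) follows from Theorem A and §2.3.**

For part (2) we need two lemmas. Let $\gamma$ be a finitely supported dimension vector on a quiver without loops. We allow one vertex of the support to be marked $\infty$, with $\gamma_\infty=1$. Let $M(\gamma)$ be the Coulomb branch of $\prod_{i\ne\infty}GL(\gamma_i)$ acting on the space of representations of dimension $\gamma$. Each vertex $i\ne\infty$ carries $\gamma_i$ coordinates on $\mathfrak t$. We give $\infty$ a single coordinate, identically $0$.

**Lemma 7.1.** *If $q(\beta)>0$ for all $0\ne\beta\le\gamma$, then $M(\gamma)$ is smooth.*

*Proof.* We induct on $|\gamma|=\sum\gamma_i$. We may assume the support is connected. If it is a single vertex, $M(\gamma)$ is a point or a pure Coulomb branch. So assume it has at least two vertices.

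Suppose the coordinates of $x\in\mathfrak t$ are not all equal. Then the localized Coulomb branch at $x$ is a product of varieties $M(\gamma')$ with $\gamma'<\gamma$. By Lemma 2.3 and induction, $\operatorname{Sing}M(\gamma)$ lies over the locus where all coordinates agree. Let $J$ be its ideal, which is Poisson. We show that $1\in J$.

Let $n_i$ be the sum of the dimensions at the other ends of the arrows incident to $i$. Then
$$\sum_i\gamma_i(2\gamma_i-n_i)=2q(\gamma)\ge2.$$
The term for $\infty$, if present, is at most $1$. So some vertex $i\ne\infty$ of the support has $k:=2\gamma_i-n_i\ge1$.

Let $x_a$ be the coordinates at $i$, let $\varepsilon_a$ be the dual coweights, and put $A(z)=\prod_a(z-x_a)$. Let $p_+(z)=\prod(z-y)$, where $y$ runs over the coordinates at the heads of arrows leaving $i$. Define $p_-$ in the same way from the tails of arrows entering $i$. Up to sign, the elements
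$$E^+=\sum_a\frac{p_+(x_a)}{A'(x_a)}u^{\varepsilon_a},\qquad E^-=\sum_a\frac{x_a^{k-1}p_-(x_a)}{A'(x_a)}u^{-\varepsilon_a}$$
are monopole operators for minuscule coweights, so they are regular functions on $M(\gamma)$.

Let $\ell$ be the mean of the coordinates at $i$ minus the mean at another vertex of the support. Then $\ell\in J$, so $E^+=\gamma_i\{E^+,\ell\}\in J$.

The next computation is a classical shifted Yangian relation. For $a\ne b$, the coefficient of $u^{\varepsilon_a-\varepsilon_b}$ in $\{E^+,E^-\}$ vanishes, because both logarithmic derivatives that occur equal $1/(x_b-x_a)$. The diagonal terms give
$$\{E^+,E^-\}=\sum_a\frac{\partial}{\partial x_a}\,\frac{x_a^{k-1}p_+(x_a)p_-(x_a)}{\prod_{b\ne a}(x_a-x_b)^2}=\sum_a\operatorname*{Res}_{z=x_a}\frac{z^{k-1}p_+(z)p_-(z)}{A(z)^2}=1.$$
The last equality holds because the numerator is monic of degree $2\gamma_i-1$. Hence $1\in J$. ∎

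**Lemma 7.2.** *Suppose $\beta\neq0$, $q(\beta)\le0$, and $q(\beta')>0$ for all $0\neq\beta'<\beta$. Then $M(\beta)$ has a singular point over $0\in\mathfrak t/W$.*

*Proof.* There are no loops, so $|\beta|\ge2$. Grade $C=\mathbb C[M(\beta)]$ by giving linear functions on $\mathfrak t$ degree $1$ and giving $u^\lambda$ degree $\frac12\sum_\chi\chi(\lambda)$. The Poisson bracket has degree $-1$. A homogeneous monopole operator of type $(\lambda,h)$ has degree $\deg h+\Delta(\lambda)$, where
$$\Delta(\lambda)=\tfrac12\sum_\chi|\chi(\lambda)|-\sum_{\alpha>0}|\alpha(\lambda)|.$$

For $n\in\mathbb Z$, let $\beta^n\le\beta$ count the coordinates of $\lambda$ that exceed $n$, including the zero coordinate at $\infty$. The distance between two coordinates is the number of $n$ such that exactly one of them exceeds $n$. Therefore
$$2\Delta(\lambda)=\sum_{n\in\mathbb Z}\big(q(\beta^n)+q(\beta-\beta^n)-q(\beta)\big).$$
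A summand is $0$ if $\beta^n\in\{0,\beta\}$, and is at least $2$ otherwise. So $\Delta(\lambda)\ge1$ unless all coordinates of $\lambda$ agree.

Thus $C=C_0\oplus C_{\ge1}$. Here $C_0=\mathbb C$ if $\infty$ is in the support, and $C_0=\mathbb C[u^{\pm(1,\dots,1)}]$ otherwise.

Take a point where $C_{\ge1}$ vanishes; it lies over $0$. We have $\{C_{\ge1},C_{\ge1}\}\subset C_{\ge1}$. So the Poisson tensor at this point has rank $0$ in the first case and rank at most $2$ in the second. The dimension of $M(\beta)$ is $2|\beta|-2\ge2$ in the first case and $2|\beta|\ge4$ in the second. Since the smooth locus is symplectic [BFN, Prop. 6.15], the point is singular. ∎

*Proof of Theorem B(2).* Choose masses $m=(m_e)_{e\in E}$ that are linearly independent over $\mathbb Q$. Such $m$ are Zariski dense. By Theorem A(3) and Corollary 4.4, it suffices to show that $X_m$ is smooth exactly when the stated condition holds.

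Consider the quiver with vertex set $(I\cup\{\infty\})\times\mathbb C$ and arrows $(s(e),c)\to(t(e),c-m_e)$. It is a disjoint union of copies of $\widetilde Q$, one for each coset of $\sum\mathbb Zm_e$ in $\mathbb C$.

A point $x\in\tilde{\mathfrak t}$ over $m$ defines a dimension vector $\gamma$ on this quiver: $\gamma_{(i,c)}$ is the number of coordinates of $x$ at $i$ that equal $c$. Translation by $x$ identifies the fibre over $m$ of the localized family with its fibre over $0$, which is $M(\gamma)$. By Lemma 2.3, $X_m$ near its fibre over $x$ is étale equivalent to $M(\gamma)$ near its fibre over $0$.

Suppose $q$ is positive on nonzero admissible vectors. Any $\beta\le\gamma$ restricts to an admissible vector on each copy of $\widetilde Q$. So every $M(\gamma)$ is smooth by Lemma 7.1, and $X_m$ is smooth.

Otherwise, take a minimal nonzero admissible $\beta$ with $q(\beta)\le0$. If its support contains a vertex over $\infty$, place $\beta$ so that this vertex is $(\infty,0)$. If not, place $\beta$ in the copy indexed by a nonzero coset. This fixes some coordinates of $x$. Put the remaining coordinates in pairwise distinct unused nonzero cosets.

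Then $M(\gamma)=M(\beta)\times(\mathbb C\times\mathbb C^\times)^k$ for some $k$. By Lemma 7.2, $X_m$ is singular. ∎

*Proof of Corollary C.* (1) Two distinct loops give a $4$-cycle in $\widetilde Q$. Its indicator vector has $q=0$, and is admissible when $\mathbf v\ge4$.

Now let $\mathbf v\le3$, so that admissible vectors have $|\beta|\le4$. The graph $\widetilde Q$ is simple and bipartite. If $\beta$ has total dimensions $s$ and $t$ on the two parts, then $q(\beta)\ge s+t-st$. Thus a nonzero admissible $\beta$ with $q(\beta)\le0$ must be the indicator vector of a $4$-cycle passing through exactly one vertex over $\infty$. Such a cycle would use two distinct framing arrows once each, so it could not close up in $\mathbb Z^E$.

(2) Removing the vertices over $\infty$ from $\widetilde Q$ leaves disjoint copies of $Q$. Distinct arrows leaving one vertex over $\infty$ end in distinct copies.

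If $\beta$ involves no vertex over $\infty$, then $q(\beta)$ is a sum of terms $q_Q(\beta')$ with $\beta'\le\mathbf v$. If it involves one, then $q(\beta)$ is $1$ plus a sum of such terms and of terms $q_Q(\beta')-\beta'_i$ with $\mathbf w_i>0$. This proves sufficiency. For necessity, take vectors supported on one copy of $Q$, with or without an adjacent vertex over $\infty$. ∎
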